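\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Hpr}{H^2_{\mathrm{pr}}}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\NS}{NS}

\title[Integral points on the moduli of quintic surfaces]{Integral points on the moduli space of quintic surfaces: finiteness outside a Hodge locus}
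\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over any number field, all but finitely many smooth quintic surfaces with good reduction outside $S$ lie in algebraic families along which the primitive cohomology is a decomposable Hodge structure. In particular, integral points on the moduli space of smooth quintic surfaces are not Zariski-dense, and this holds over every $\ZZ$-finitely generated integral domain of characteristic zero. The proof combines Schmidt's subspace theorem on \'etale covers with a new Hodge-theoretic criterion for a degenerating family of quintic surfaces to have good reduction.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

This paper proves an unconditional finiteness theorem for smooth quintic surfaces with good reduction. Call a smooth quintic surface $X\subset\PP^3_\CC$ \emph{simple} if its primitive cohomology $\Hpr(X,\QQ)$ has no Hodge substructure other than $0$ and itself. A very general quintic is simple. Let $\mathscr{M}$ be the coarse moduli space of smooth quintic surfaces.

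\begin{theorem}[Main Result, I]\label{thm:main}
Let $K\subset\CC$ be a number field and let $S$ be a finite set of finite places of $K$. There is a closed subvariety $Z\subsetneq\mathscr{M}_{\Qbar}$ with the following properties.
\begin{enumerate}
\item No point of $Z(\CC)$ corresponds to a simple quintic.
\item All but finitely many $\OO_{K,S}$-isomorphism classes of smooth quintic surfaces in $\PP^3_{\OO_{K,S}}$ have their moduli point in $Z$.
\end{enumerate}
In particular, only finitely many smooth quintic surfaces in $\PP^3_{\OO_{K,S}}$ are simple, up to $\OO_{K,S}$-isomorphism.
\end{theorem}

The Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar--Loughran \cite{JL1}, predicts that there are only finitely many smooth hypersurfaces of given dimension and degree $d\geq3$ over $\OO_{K,S}$. It is known for plane curves by Faltings \cite{Fal1}, for cubic surfaces by Scholl \cite{Scholl}, and for quartic surfaces and cubic fourfolds by Andr\'e \cite{And}. Javanpeykar--Loughran proved it for hypersurfaces of Hodge level at most one and for sextic surfaces. Among surfaces, the quintic is the first open case. Its Hodge structure cannot in general be built from abelian varieties \cite[\S7]{Del2}, so the usual reduction to Faltings's theorem is not available.

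Javanpeykar--Litt \cite{JLitt} showed that finiteness and non-density of integral points on the moduli of hypersurfaces pass from number fields to finitely generated fields. Their results are conditional on the case of number fields. Theorem \ref{thm:main} supplies that hypothesis for the non-density of quintic surfaces. Write $\mathrm{Hilb}_{5,2}$ for the Hilbert scheme of smooth quintic surfaces in $\PP^3_\ZZ$.

\begin{theorem}[Main Result, II]\label{thm:density}
For every $\ZZ$-finitely generated integral domain $R$ of characteristic zero, the set $\mathrm{Hilb}_{5,2}(R)$ is not Zariski-dense in $\mathrm{Hilb}_{5,2}$.
\end{theorem}

Lawrence--Venkatesh \cite{LV} proved the analogous statement for $R=\ZZ[1/S]$ and hypersurfaces of large dimension and degree. Their method needs very spread-out Hodge numbers, and the explicit ranges found by Ji \cite{Ji} begin in dimension about $2000$. In all dimensions and degrees, the integral points are known to be sparse when counted by height \cite{ELV,BM}. Our argument is of a different kind: it uses neither $p$-adic Hodge theory nor the finiteness of Galois representations.

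\subsection{A criterion for good reduction}
The new ingredient is geometric. It may be viewed as a N\'eron--Ogg--Shafarevich criterion.

\begin{theorem}[Main Result, III]\label{thm:criterion}
Let $(T,0)$ be a smooth pointed complex curve, and consider a family of smooth quintic surfaces over $T\setminus\{0\}$. Suppose that the limit mixed Hodge structure on $\Hpr$ at $0$ is simple (and hence pure). Then, after a finite base change, the family extends over $0$ as a family of smooth quintic surfaces.
\end{theorem}

Purity alone is not enough, as a nodal degeneration shows. The analogue for plane quartics is false, since they can degenerate to a hyperelliptic curve with simple Jacobian. Particular degenerations of quintics with finite monodromy were classified by Horikawa \cite{Hor1} (smooth limits) and by Rana \cite{Rana} (limits with one Wahl singularity). Theorem \ref{thm:criterion} makes no assumption on the singularities of the limit.

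To prove it, we isolate the component of a semistable model that carries the holomorphic two-forms. Noether's formula and a discriminant computation show that this component is birational either to a smooth quintic or to an elliptic surface of Picard number $6$ (Section \ref{sec:limits}). We exclude the second possibility with the threefold $z^5=f$, the cyclic cover of $\PP^3$ branched along the quintic; such covers were used to study monodromy by Carlson--Toledo \cite{CT}. The elliptic fibration produces a Deligne--Mostow variation of Hodge structure on $\PP^1$ whose cohomology must fit inside that of the threefold. We show that it does not fit (Section \ref{sec:cyclic}).

\subsection{From good reduction to integral points}
The space $\mathscr{M}$ is affine, so integral points of large height must approach its boundary at some place. Consider a subvariety that contains a simple quintic. Theorem \ref{thm:criterion} implies that the monodromy drops along each of its boundary divisors. These divisors therefore break into arbitrarily many disjoint components in \'etale covers, and the subspace theorem shows that integral points cannot approach them closely enough.

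The idea of applying the subspace theorem on a cover where the boundary splits is not ours. It goes back to Corvaja--Zannier \cite{CZ} and Faltings \cite{Fal2}; see also \cite{Levin,Aut,MR,RV,AM}. The version we need, Proposition \ref{prop:approx}, is an instance of the method of Ru--Vojta \cite{RV}. We include its short proof.

We do not prove the full Shafarevich conjecture for quintic surfaces. Theorem \ref{thm:main} says nothing about the integral points of $Z$, such as quintics containing a line. Our proof of Theorem \ref{thm:criterion} is also specific to degree five.

\begin{con}
We regard $\Qbar$ as a subfield of $\CC$. Heights $h_L$ and Weil functions $\lambda_{E,v}$ are normalized so that they are compatible with field extensions. We write $m_S(E,\cdot)=\sum_v\lambda_{E,v}$, where $v$ runs over $S$ and the infinite places. For a real number $x$, we write $\fr{x}\in[0,1)$ for its fractional part.
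\end{con}

\section{Integral points and \'etale covers}

Let $\overline{W}$ be a smooth connected projective variety over $\Qbar$ of dimension $n\geq1$. Let $W\subset\overline{W}$ be the complement of a simple normal crossings divisor, and let $E$ be a component of that divisor. Write $E^\circ$ for the complement in $E$ of the other components. Let $\Pi_E\subset\pi_1(W(\CC))$ be the image of the fundamental group of a punctured tubular neighbourhood of $E^\circ$.

\begin{definition}
We say that $E$ \emph{splits} if the closure of $\Pi_E$ in the profinite completion of $\pi_1(W(\CC))$ has infinite index.
\end{definition}

\begin{proposition}\label{prop:approx}
Assume that $E$ splits, and let $L$ be a big and globally generated divisor on $\overline{W}$. Let $K$ be a number field over which these data are defined, and let $\mathcal{W}$ be a model of $W$ over $\OO_{K,S}$. For every $\epsilon>0$, the inequality
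\[ m_S(E,P)\leq\epsilon\, h_L(P)+O(1) \]
holds for all $P\in\mathcal{W}(\OO_{K,S})$ outside a proper closed subset.
\end{proposition}

\begin{proof}
Fix an integer $c\geq4/\epsilon$ and an ample divisor $H$ such that $H-L$ and $H+E$ are globally generated. Since $E$ splits, there is a connected Galois \'etale cover of $W$, with group $G$, such that the image of $\Pi_E$ in $G$ has index
\begin{equation}\label{eq:r}
r>2nc(c+1)^{n-1}(H^{n-1}\cdot E)/L^n .
\end{equation}
Let $\pi:Y\to\overline{W}$ be the normalization of $\overline W$ in this cover. Locally, $Y$ is the quotient of a Kummer cover of a polydisc, so $\pi^{-1}(E)$ is locally irreducible. Hence $\pi^*E=E_1+\dots+E_r$, where the $E_i$ are pairwise disjoint effective Cartier divisors permuted transitively by $G$.

The sheaf $\mathscr{G}=\pi_*\OO_{\pi^*E}$ has generic rank $|G|$ on $E$. For $0\leq j<ck$, the disjointness of the $E_i$ gives
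\[
h^0(E_i,k\pi^*L-jE_i)=\tfrac1r\,h^0\bigl(E,\mathscr{G}(kL-jE)\bigr)\leq\tfrac1r\,h^0\bigl(E,\mathscr{G}((c+1)kH)\bigr).
\]
Summing over $j$, we find that $H^0(Y,k\pi^*L-ckE_i)$ has codimension at most
\[
\frac{|G|}{r}\cdot\frac{c(c+1)^{n-1}(H^{n-1}\cdot E)}{(n-1)!}\,k^n+O(k^{n-1})
\]
in $H^0(Y,k\pi^*L)$. The latter space has dimension $N=|G|L^nk^n/n!+O(k^{n-1})$. By \eqref{eq:r}, we can therefore fix $k$ and bases $\mathcal{B}_1,\dots,\mathcal{B}_r$ of $H^0(Y,k\pi^*L)$ such that at least half of the members of $\mathcal{B}_i$ vanish on $ckE_i$.

By the Chevalley--Weil theorem, every $P\in\mathcal{W}(\OO_{K,S})$ lifts to a point $P'\in Y(K')$, for a number field $K'$ independent of $P$. Enlarge $K'$ so that the $E_i$ and $\mathcal{B}_i$ are defined over it. Let $S'$ be the set of places of $K'$ that are infinite or lie over $S$. As the $E_i$ are disjoint, we have $\lambda_{\pi^*E,v}\leq\max_i\lambda_{E_i,v}+O(1)$ for $v\in S'$. Thus
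\[
\frac{N}{2}\,ck\;m_S(E,P)\leq\sum_{v\in S'}\max_i\sum_{s\in\mathcal{B}_i}\lambda_{\operatorname{div}(s),v}(P')+O(1).
\]
By Schmidt's subspace theorem \cite[Theorem 7.2.2]{BG}, the right-hand side is at most $(N+1)k\,h_L(P)+O(1)$ when $P'$ avoids finitely many divisors in $|k\pi^*L|$. This gives $m_S(E,P)\leq(4/c)h_L(P)+O(1)$.
\end{proof}

\section{Limits of quintic surfaces}\label{sec:limits}

In this section and the next, we work with a family as in Theorem \ref{thm:criterion}. We freely shrink $T$ and replace it by finite covers. Thus the family is defined by a quintic form $f$ with coefficients in $\CC(T)$, and it has a semistable model $\mathcal{X}\to T$. Let $t$ be a local parameter at $0$. Recall that $\Hpr$ has Hodge numbers $(4,44,4)$ and discriminant $\pm5$.

We will apply the following observation twice.

\begin{lemma}\label{lem:subq}
Let $\mathcal{Y}\to T$ be a proper morphism that is smooth over $T\setminus\{0\}$. Let $U$ be an open subset of the special fibre along which it is also smooth. Then the natural map $H^i_c(U)\to H^i(U)$ factors through the limit $H^i_{\lim}$ as a morphism of mixed Hodge structures. The map $H^i_c(U)\to H^i_{\lim}$ respects cup products.
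\end{lemma}

\begin{proof}
The limit is the cohomology of the complex of nearby cycles $\psi\QQ$ on the special fibre. The restriction of $\psi\QQ$ to $U$ is the constant sheaf, and the same holds for the corresponding mixed Hodge modules \cite{Saito}. Topologically, the two maps are induced by embedding a large compact part of $U$ into a nearby fibre.
\end{proof}

Since the limit is pure, the geometric genera of the components of $\mathcal{X}_0$ add up to $4$ \cite[\S4]{Mor}. Choose a component $\Sigma$ with $p_g(\Sigma)>0$. Let $\mathrm{T}(\Sigma)\subset H^2(\Sigma,\QQ)$ be the orthogonal complement of the N\'eron--Severi group, and let $U\subset\Sigma$ be the complement of the double curves.

The map $H^2_c(U)\to H^2_{\lim}$ factors through $\mathrm{gr}^W_2H^2_c(U)$, which contains $\mathrm{T}(\Sigma)$. So $\mathrm{T}(\Sigma)$ embeds isometrically in $H^2_{\lim}$. It contains no Hodge classes, so it lands in the primitive part. By simplicity,
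\begin{equation}\label{eq:T}
p_g(\Sigma)=4,\qquad\dim\mathrm{T}(\Sigma)=52,\qquad\operatorname{disc}\mathrm{T}(\Sigma)\equiv\pm5\ \text{ modulo squares}.
\end{equation}

The direct image of $\omega_{\mathcal{X}/T}$ is locally free of rank $4$, with fibre $H^0(\Sigma,K_\Sigma)$ at $0$. Its generic fibre consists of the forms $\Res(\ell\,\Omega/f)$, where $\ell$ is a linear form and $\Omega$ is the standard generator of $\omega_{\PP^3}(4)$. We may therefore choose coordinates $x_0,\dots,x_3$ over $\CC(T)$ such that the forms $\Res(x_i\Omega/f)$, multiplied by a common power of $t$, restrict to a basis of $H^0(\Sigma,K_\Sigma)$. Scale $f$ so that it is regular at $0$ with non-zero reduction $f_0$. The canonical map of $\Sigma$ is then $(x_0:\dots:x_3)$. Its image $C\subset\PP^3$ is non-degenerate and lies in $\{f_0=0\}$.

\begin{proposition}\label{prop:dichotomy}
One of the following holds.
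\begin{enumerate}
\item The surface $\{f_0=0\}$ is smooth.
\item The minimal model $\Sigma'$ of $\Sigma$ is an elliptic surface over $\PP^1$ with Euler number $60$ and Picard number $6$. Moreover, $C$ is a twisted cubic and $\Sigma'\to C$ is the elliptic fibration.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q$ be the irregularity and $\rho$ the Picard number of $\Sigma'$. By \eqref{eq:T} we have $b_2(\Sigma')=52+\rho$. Noether's formula gives
\[ K_{\Sigma'}^2=12(5-q)-(2-4q+52+\rho)=6-8q-\rho. \]
As $K_{\Sigma'}$ is nef, it follows that $q=0$ and $K^2_{\Sigma'}=6-\rho$.

Suppose that $K^2_{\Sigma'}=0$. Then $\Sigma'$ is elliptic over $\PP^1$ with $\chi(\OO_{\Sigma'})=5$. By the canonical bundle formula, the moving part of $|K_{\Sigma'}|$ is the pull-back of $|\OO_{\PP^1}(3)|$. This is case (2). Otherwise $\Sigma'$ is of general type, and Noether's inequality gives $K^2_{\Sigma'}\geq2p_g-4=4$.

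Suppose that $K^2_{\Sigma'}=4$, so that $\rho=2$. By Horikawa \cite[\S1]{Hor2}, a minimal surface with $K^2=p_g=4$ admits a morphism of degree two to a Hirzebruch surface. Pulling back divisors gives a sublattice of $\NS(\Sigma')$ of rank $2$ and discriminant $-4$. Since $H^2(\Sigma',\ZZ)$ is unimodular, the discriminant of $\mathrm{T}(\Sigma)$ is then $\pm1$ modulo squares. This contradicts \eqref{eq:T}.

Finally, suppose that $K^2_{\Sigma'}=5$, so that $\rho=1$. As $5$ is squarefree, $K_{\Sigma'}$ generates $\NS(\Sigma')$ modulo torsion. Hence it is ample, and every canonical divisor is reduced and irreducible. So $C$ is not a curve. Nor is it a quadric, as one sees by pulling back a general tangent plane.

Thus $C$ is a surface of degree at least $3$. The product of $\deg C$ and the degree of the canonical map is at most $5$, so that map is birational. A surface of degree at most $4$ in $\PP^3$ has geometric genus at most $1$, so $\deg C=5$ and $C=\{f_0=0\}$. It follows that $|K_{\Sigma'}|$ has no base points, and that $\Sigma'\to C$ is finite and birational. The pull-back of $\omega_C=\OO_C(1)$ is $K_{\Sigma'}$, so the conductor is trivial and $C\cong\Sigma'$. This is case (1).
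\end{proof}

\emph{From now until the end of Section \ref{sec:cyclic}, we assume that case (2) holds.} Our aim is a contradiction. Choose coordinates in which $C=\{(1:\theta:\theta^2:\theta^3)\}$, and put $k=\CC(\theta)$. On the chart $x_0=1$ we use the coordinates $\theta=x_1$, $\xi=x_2-\theta^2$ and $\eta=x_3-\theta^3$.

\begin{lemma}\label{lem:normalform}
There is a polynomial change of variables $(\xi,\eta)\mapsto(x,y)$, invertible over $k[t,t^{-1}]$, after which
\[ f=t^{2m}\bigl(g+O(t)\bigr),\qquad g=Ay^2-P(x). \]
Here $m$ is an integer, $A\in k^\times$, and $P\in k[x]$ is squarefree of degree $3$ or $4$. The generic fibre of $\Sigma'\to C$ is birational to the curve $g=0$.
\end{lemma}

\begin{proof}
The form $f_0$ has multiplicity at most $2$ along $C$. Otherwise it would vanish on every secant line of $C$, and these lines cover a dense subset of $\PP^3$. Make a $k$-linear change of $(\xi,\eta)$, apply Weierstrass preparation in $k[[t,\xi,\eta]]$, and complete the square. We obtain
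\[ f=u\cdot(\eta-a)\quad\text{or}\quad f=u\cdot\bigl((\eta-a)^2-p\bigr), \]
where $u$ is a unit and $a,p\in k[[t,\xi]]$ have no constant term.

Let $\mathcal{K}$ be the completion of $\CC(\mathcal{X})$ along $\Sigma$. It has uniformizer $t$ and contains $k((t))$, and $\xi$ and $\eta$ have positive valuation in it. Its residue field $\CC(\Sigma)$ is a function field of genus one over $k$, in which $k$ is algebraically closed.

There are $\xi_0\in tk[t]$ and $l\geq1$ such that $x=(\xi-\xi_0)/t^l$ is a unit of $\mathcal K$ whose residue is transcendental over $k$. Indeed, otherwise successive approximation would give $\xi\in k[[t]]$, and then $\CC(\Sigma)$ would be algebraic over $k$.

Let $\mathcal{K}_0\subset\mathcal{K}$ be the closure of $k((t))(x)$. It has residue field $k(x)$ and contains $a$ and $p$, and $\mathcal{K}=\mathcal{K}_0(\eta)$. Since $\CC(\Sigma)\neq k(x)$, we are in the second case above, and $\mathcal{K}=\mathcal{K}_0(\sqrt p)$ is an unramified quadratic extension. Therefore $p=t^{2m}(P_1(x)+O(t))$ with $m\geq1$ and $P_1\in k[x]$, and $\CC(\Sigma)=k(x,\sqrt{P_1})$.

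Let $a'\in k[x][t]$ be the truncation of $a(t,\xi_0+t^lx)$ modulo $t^{m+1}$, and put $y=(\eta-a')/t^m$. Then $f$ has the stated form, with $A=u(0)$ and $P=AP_1$.

It remains to show that $P$ is squarefree. The suitably scaled form $\Res(x_0\Omega/f)$ restricts on $\Sigma$ to a non-zero holomorphic form, and this is a $k^\times$-multiple of $d\theta\wedge dx/y$. Hence $dx/y$ is a regular differential on the genus one curve with function field $\CC(\Sigma)$. Write $P_1=Q^2P_2$ with $P_2$ squarefree, so that $\deg P_2\in\{3,4\}$. The differential $dx/(Q\sqrt{P_2})$ is regular only if $Q$ is constant.
\end{proof}

\section{The cyclic cover}\label{sec:cyclic}

\subsection{A variation of Hodge structure on the line}
Consider the family of smooth quintic threefolds $z^5=t^{-2m}f$ over $T\setminus\{0\}$. The group $\mu_5$ acts on it through $z$. Let $\chi$ be the character by which $\mu_5$ acts on $H^{3,0}$, that is, on $z^{-4}$.

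By Griffiths's description of the cohomology of a hypersurface, the $\chi$-parts of $H^{3,0}$, $H^{2,1}$, $H^{1,2}$ and $H^{0,3}$ are the pieces of degree $0$, $5$, $10$ and $15$ of the Jacobian ring of $f$. This ring has Hilbert series $(1+q+q^2+q^3)^4$. So the four dimensions are
\[ 1,\quad 40,\quad 10,\quad 0. \]

Write $P=B\prod_i(x-r_i)$ with $B\in k^\times$. Choose a sufficiently small dense open subset $j:C^\circ\hookrightarrow C\cong\PP^1$, and put
\[ U=\{z^5=g,\ z\neq0\}\subset C^\circ\times\mathbb{A}^3. \]
By Lemma \ref{lem:normalform}, $U$ is the special fibre of a smooth $T$-scheme whose other fibres are open subsets of our threefolds. Glue this scheme to the family of threefolds and compactify. Let $\mathsf{H}$ be the $\chi$-part of the image of $H^3_c(U)\to H^3(U)$. Lemma \ref{lem:subq} shows that $\mathsf{H}$ is a subquotient of the $\chi$-part of $H^3_{\lim}$. Therefore
\begin{equation}\label{eq:fit}
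\dim\mathsf{H}\leq51,\qquad h^{1,2}(\mathsf{H})\leq10,\qquad\text{and}\quad h^{3,0}(\mathsf{H})=1\ \text{ if }\dim\mathsf{H}=51.
\end{equation}

To describe $\mathsf{H}$, project a fibre $U_\theta$ to the $x$-line. The fibre over a root of $P$ is $\mathbb{G}_m$, whose cohomology has no $\chi$-part. Any other fibre is a curve of genus two with its three $\mu_5$-fixed points removed. The $\chi$-part of its cohomology is the line spanned by the holomorphic form $dy/z^4$. The periods of this form are constant multiples of $A^{-1/2}P(x)^{-3/10}$.

The resulting rank one local system on the $x$-line has non-trivial monodromy at each $r_i$ and at $\infty$. So the $\chi$-part of the cohomology of $U_\theta$ is concentrated in degree two, and is the same with or without compact supports. These spaces form a polarized complex variation of Hodge structure $\VV$ on $C^\circ$ of rank $\deg P-1$. It is the Deligne--Mostow variation \cite{DM} with periods
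\[ A^{-1/2}\int x^iP(x)^{-3/10}\,dx, \]
with its Hodge types shifted by $(1,0)$. If $\deg P=3$, it is purely of type $(1,1)$. If $\deg P=4$, its $(2,0)$-part is the line bundle $\mathscr{F}$ spanned by the class $\sigma$ of $dx\wedge dy/z^4$, and the rest has type $(1,1)$.

The Leray spectral sequence now gives $\mathsf{H}=H^1(\PP^1,j_*\VV)$. For a point of $\PP^1$, let $d$ be the codimension in $\VV$ of the invariants of the local monodromy. The Euler characteristic formula gives
\begin{equation}\label{eq:dim}
\dim\mathsf{H}\geq\sum d-2\operatorname{rk}\VV.
\end{equation}
Here and below, an unlabelled sum runs over all points of $\PP^1$.

\subsection{Comparison with the elliptic fibration}
Let $J\to\PP^1$ be the Jacobian fibration of $\Sigma'$. For a point of $\PP^1$, let $e$ be the Euler number of the fibre of $J$, and let $n+1$ be its number of components. By Proposition \ref{prop:dichotomy} and the Shioda--Tate formula,
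\begin{equation}\label{eq:ST}
\sum e=60,\qquad\sum n+\operatorname{rk}J(k)=4.
\end{equation}
So each fibre has type $\mathrm{I}_0,\dots,\mathrm{I}_5$, II, III, IV or $\mathrm{I}_0^*$. If a fibre of type $\mathrm{I}_5$ occurs, then all other fibres have $n=0$. Call a point of $\PP^1$ \emph{odd} if $\deg P=4$ and $AB$ has odd order there.

\begin{lemma}\label{lem:congruence}
At every point with fibre not of type $\mathrm{I}_5$, we have $d\geq e-n$. The inequality is strict if the point is odd.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive fifth root of unity. The function $A^{-1/2}P^{-3/10}=(AP)^{-1/2}P^{1/5}$ defines a local system of free $\ZZ[\zeta]$-modules of rank one. Its reduction modulo $1-\zeta$ is the quadratic character of $\sqrt{AP}$, with coefficients in $\FF_5$.

Hence $\VV$ has a lattice whose reduction is the anti-invariant part of $H^1(\{Ay^2=P\},\FF_5)$. If $\deg P=3$, this is $H^1(J_\theta,\FF_5)$. If $\deg P=4$, it is an extension of the quadratic character of $\sqrt{AB}$ by $H^1(J_\theta,\FF_5)$.

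The dimension of the space of invariants can only increase under reduction. The invariants in $H^1(J_\theta,\FF_5)$ have codimension $0$ for type $\mathrm{I}_0$, codimension $1$ for types $\mathrm{I}_1,\dots,\mathrm{I}_4$, and codimension $2$ for the additive types. In each case this number is $e-n$. At an odd point, the quadratic character has no invariants and so contributes one more.
\end{proof}

At a fibre of type $\mathrm{I}_5$ we have $e-n=1$, so trivially $d\geq e-n-1$. Thus $\sum d\geq60-4-1=55$.

If $\deg P=3$, then \eqref{eq:dim} gives $\dim\mathsf{H}\geq51$. But $h^{3,0}(\mathsf{H})=0$ in this case, since $\VV$ has type $(1,1)$. This contradicts \eqref{eq:fit}. So $\deg P=4$, and \eqref{eq:fit} and \eqref{eq:dim} give
\begin{equation}\label{eq:57}
\sum d\leq57.
\end{equation}

\subsection{Local exponents}
Fix a point of $\PP^1$ with local parameter $w$, and extend the valuation $v$ to Puiseux series in $w$. Put
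\[
\kappa=\frac{v(AB)}2,\qquad\delta=\min_{i\neq i'}v(r_i-r_{i'}),\qquad D=\sum_{i\neq i'}\bigl(v(r_i-r_{i'})-\delta\bigr),\qquad s_0=\frac{v(B)}5-\kappa-\frac\delta5,
\]
where the sum is over ordered pairs. The point is odd exactly when $\kappa\notin\ZZ$.

A \emph{cluster} is a set of at least two roots cut out by a disc. Its \emph{depth} is the minimum of $v(r_i-r_{i'})$ over its pairs of roots. The four roots form a cluster of depth $\delta$. We write $\delta+\beta$ for the depth of a cluster of three roots. For a cluster of two roots, we write $\alpha$ (or $\alpha_1,\alpha_2$) for the amount by which its depth exceeds that of the next larger cluster.

\begin{lemma}\label{lem:table}
The local monodromy of $\VV$ has finite order, with eigenvalues $\exp(2\pi\sqrt{-1}\,s_i)$ for $i=0,1,2$. The section $\sigma$ has Hodge norm comparable to $|w|^{s_0}$. The possible configurations of smaller clusters, and the corresponding values of $s_1$ and $s_2$ modulo $\ZZ$, are as follows.
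\[
\begin{array}{cllcccc}
 &\text{smaller clusters}&\text{conditions}&s_1&s_2&D&\nu\\ \hline
\mathrm{(a)}&\text{none}&\delta\in\frac13\ZZ\cup\frac14\ZZ&s_0+\delta&s_0+2\delta&0&\kappa+\delta\\[2pt]
\mathrm{(b)}&\text{a triple}&\delta\in\ZZ&s_0+\frac{\beta}{10}&s_1+\beta&6\beta&\kappa+\frac\beta2\\[2pt]
\mathrm{(c)}&\text{a pair}&\delta\in\frac12\ZZ&s_0+\delta&s_0+\frac{2\alpha}5&2\alpha&\kappa+\delta\\[2pt]
\mathrm{(d)}&\text{a pair in a triple}&\delta,\beta\in\ZZ&s_0+\frac{\beta}{10}&s_1+\frac{2\alpha}5&6\beta+2\alpha&\kappa+\frac\beta2\\[2pt]
\mathrm{(e)}&\text{two pairs}&\delta,2\alpha_i\in\ZZ&s_0+\frac{2\alpha_1}5&s_0+\frac{2\alpha_2}5&2\alpha_1+2\alpha_2&\kappa\\[2pt]
\mathrm{(f)}&\text{two conjugate pairs}&\delta\in\frac12+\ZZ&s_0+\frac{2\alpha_1}5&s_1+\frac12&2\alpha_1+2\alpha_2&\kappa+\delta
\end{array}
\]
In cases (a) and (b), the fibre of $J$ is smooth or additive, and $\nu\equiv e/12$ modulo $\ZZ$. In cases (c)--(f), it has type $\mathrm{I}_e$ with $e=2\alpha$ or $e=2\alpha_1+2\alpha_2$, and $\nu\in\ZZ$.
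\end{lemma}

\begin{proof}
Take a cluster of depth $\varrho$ whose roots have mean $c$, and substitute $x=c+w^\varrho x'$. As $w\to0$, the roots of the cluster tend to $b\geq2$ distinct points of the $x'$-line. If the cluster is Galois-stable, the local Galois group permutes these points by a rotation whose order is the denominator of $\varrho$. This gives the column of conditions.

Give each of the $b$ points a weight equal to $3/10$ times the number of roots tending to it. Neither these weights nor their sum is an integer. So the annuli separating the clusters have no twisted cohomology. By Mayer--Vietoris, a nearby fibre of $\VV$ is the direct sum, over all clusters, of the twisted cohomology groups of these pointed lines.

The summand of a cluster has basis $x'^{\,i}dx'$ for $0\leq i\leq b-2$. If the cluster is Galois-stable, these are eigenvectors for the monodromy. The exponent of each is the order in $w$ of $A^{-1/2}P^{-3/10}(x-c)^idx$ after the substitution.

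For the full cluster this order is $s_0+i\delta$. Passing to a triple increases the order for $i=0$ by $(1-\frac9{10})\beta$. Passing to a pair increases it by $(1-\frac6{10})\alpha$. In case (f) the monodromy exchanges two summands. This gives the values of $s_1$ and $s_2$. Since both increases are positive, the largest periods of $\sigma$ have order $s_0$.

The same computation with $1/2$ in place of $3/10$ shows that the leading periods of $dx/(Ay)$ on the curve $g=0$ have order $-\nu$ modulo $\ZZ$, up to a logarithm. In cases (a) and (b) the reduction is potentially good, and this order is $-e/12$ modulo $\ZZ$. In the other cases the $j$-invariant has a pole of order $2\alpha$ or $2\alpha_1+2\alpha_2$. The fibre is then multiplicative, since the additive fibres with this property have $n\geq5$. Hence $\nu\in\ZZ$.
\end{proof}

Put $N=\fr{s_1}+\fr{s_2}$.

\begin{lemma}\label{lem:global}
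We have
\begin{equation}\label{eq:A}
\sum\Bigl(\frac D{60}+N\Bigr)\leq12.
\end{equation}
If $h^{3,0}(\mathsf{H})=1$, then also
\begin{equation}\label{eq:B}
\sum\Bigl(\frac e5-N+\fr{-s_0}\Bigr)\geq2.
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda=\sum s_0$. The elements $A$, $B$ and $\prod_{i\neq i'}(r_i-r_{i'})$ lie in $k^\times$. So $\sum v(A)=\sum v(B)=\sum(12\delta+D)=0$, and hence $\lambda=\sum D/60$.

Let $\mathscr{V}^{\geq0}$ be the extension of $\VV\otimes\OO$ to $\PP^1$ by sections of bounded norm, and let $\mathscr{V}^{>-1}$ be its extension by square-integrable sections. Let $\mathscr{F}^{\geq0}$ and $\mathscr{F}^{>-1}$ be the induced extensions of $\mathscr{F}$, and put $\mathscr{Q}=\mathscr{V}^{\geq0}/\mathscr{F}^{\geq0}$. Zucker's description of the Hodge structure on $H^1(\PP^1,j_*\VV)$ \cite{Zucker} gives
\[ \mathsf{H}^{3,0}=H^0(\PP^1,\mathscr{F}^{>-1}\otimes\Omega^1),\qquad\mathsf{H}^{1,2}=H^1(\PP^1,\mathscr{Q}). \]

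Using the section $\sigma$, we compute
\[ \deg\mathscr{F}^{\geq0}=\lambda-\sum\fr{s_0},\qquad\deg\mathscr{F}^{>-1}=\lambda+\sum\fr{-s_0}. \]
The residue theorem gives $\deg\mathscr{V}^{\geq0}=-\sum(\fr{s_0}+N)$. So $\mathscr{Q}$ has rank $2$ and degree $-\lambda-\sum N$. By Riemann--Roch and \eqref{eq:fit},
\[ \lambda+\sum N-2\leq h^{1,2}(\mathsf{H})\leq10. \]
This is \eqref{eq:A}.

If $h^{3,0}(\mathsf{H})=1$, then $\lambda+\sum\fr{-s_0}=2$. Subtracting \eqref{eq:A} and adding $\sum e/5=12$ gives \eqref{eq:B}.
\end{proof}

The next two lemmas bound the terms of these sums in the opposite direction. We refer to the cases of Lemma \ref{lem:table}.

\begin{lemma}\label{lem:localA}
If the fibre has type $\mathrm{I}_0$, $\mathrm{I}_1$ or $\mathrm{II}$, then $D/60+N\geq13e/60$, with strict inequality at an odd point. If it has type $\mathrm{I}_5$, then $D\geq5$.
\end{lemma}

\begin{proof}
The table shows that $D\geq e$ for multiplicative fibres, which proves the last claim. Note also that $N$ is at least the distance from $s_1-s_2$ to the nearest integer.

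\emph{Type $\mathrm{I}_0$.} We only need to check strictness at an odd point. In case (b), $D>0$. In case (a), $\delta\equiv1/2$, so $N\geq1/2$.

\emph{Type $\mathrm{I}_1$.} We have $D\geq1$, and case (e) cannot occur. In case (c), $s_2-s_1\equiv\frac15-\delta$ and $\delta\equiv\kappa$. So $N\geq1/5$, and $N\geq3/10$ at an odd point. In case (d), $N\geq1/5$ and $D>1$. In case (f), $N\geq1/2$.

\emph{Type $\mathrm{II}$.} Here $\nu\equiv1/6$. In case (b), this gives $\beta\in\frac13+2\ZZ$ if the point is not odd, and $\beta\in\frac43+2\ZZ$ if it is odd. So $D\geq2$, and $D\geq8$ at an odd point. In both situations $s_1\in\frac1{30}+\frac15\ZZ$ and $s_2\equiv s_1+\frac13$. The pair $(30\fr{s_1},30\fr{s_2})$ is therefore one of
\[ (1,11),\ (7,17),\ (13,23),\ (19,29),\ (25,5). \]
Thus $N\geq2/5$, which suffices.

In case (a) we must have $\kappa\equiv1/2$ and $\delta\equiv2/3$. Then $s_1\in\frac1{30}+\frac15\ZZ$ and $s_2\equiv s_1+\frac23$, so the pair is one of
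\[ (1,21),\ (7,27),\ (13,3),\ (19,9),\ (25,15). \]
Thus $N\geq16/30>26/60$.
\end{proof}

\begin{lemma}\label{lem:localB}
Suppose that the point is not odd, that $n\leq3$, and that $d=e-n$. Then
\[ \psi:=\frac e5-N+\fr{-s_0}\leq\frac{3n}5. \]
\end{lemma}

\begin{proof}
We have $\kappa\in\ZZ$. Since the monodromy has finite order, $d$ is the number of non-integers among $s_0,s_1,s_2$.

\emph{Type $\mathrm{I}_0$.} Here $d=0$, so $\psi=0$.

\emph{Type $\mathrm{I}_e$ with $1\leq e\leq4$.} Here $d=1$ and $n=e-1$. Since $\nu\in\ZZ$, we have $\delta\in\ZZ$, so case (f) cannot occur.
\begin{itemize}
\item In case (c), $s_1\equiv s_0$, so both are integers. Then $N=e/5$ and $\psi=0$.
\item In case (d), $s_2-s_1\equiv e/5$ is not an integer. So $s_0$ and one of $s_1,s_2$ are integers. Then $N$ is $e/5$ or $1-e/5$, and $\psi\leq\max(0,(2e-5)/5)\leq3n/5$.
\item In case (e), neither $s_1-s_0$ nor $s_2-s_0$ is an integer. So $s_1$ and $s_2$ are integers, and $2\alpha_1=2\alpha_2=e/2$. Then $N=0$ and $\fr{-s_0}=e/10$. Thus $\psi=3e/10$, which is at most $3n/5$ because $e\geq2$.
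\end{itemize}

\emph{Types $\mathrm{II}$, $\mathrm{III}$, $\mathrm{IV}$.} Here $e=n+2\in\{2,3,4\}$ and $d=2$, so exactly one $s_i$ is an integer.

In case (b), $\beta\in\frac e6+2\ZZ$. So $s_1\in\frac e{60}+\frac15\ZZ$ and $s_2\in\frac{11e}{60}+\frac15\ZZ$ are not integers. Hence $s_0\in\ZZ$ and $\psi=e/5-N$. For type II we saw above that $N\geq2/5$. For types III and IV we have $e\leq3n$.

In case (a), $\delta\equiv e/12$, which excludes type II.
\begin{itemize}
\item For type III, $s_0\in-\frac1{20}+\frac15\ZZ$, so the integer among the $s_i$ is $s_1\equiv s_0+\frac14$. Then $N=\fr{-s_0}=1/4$ and $\psi=3/5$.
\item For type IV, $s_0\in-\frac1{15}+\frac15\ZZ$, so the integer is $s_2\equiv s_0+\frac23$. Then $N=\fr{-s_0}=2/3$ and $\psi=4/5\leq6/5$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:density} and \ref{thm:criterion}}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
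By Proposition \ref{prop:dichotomy}, it suffices to derive a contradiction in the setting of Section \ref{sec:cyclic}. There we showed that $\deg P=4$. We distinguish three cases.

\emph{Case 1: $AB$ is not a square in $k$, and no fibre has type $\mathrm{I}_5$.} There are at least two odd points. Lemma \ref{lem:congruence} and \eqref{eq:ST} give $\sum d\geq60-4+2=58$. This contradicts \eqref{eq:57}.

\emph{Case 2: $AB$ is not a square, and some fibre has type $\mathrm{I}_5$.} All other fibres have type $\mathrm{I}_0$, $\mathrm{I}_1$ or II. Their Euler numbers add up to $55$, and at least one of them lies over an odd point. Lemma \ref{lem:localA} gives
\[ \sum\Bigl(\frac D{60}+N\Bigr)>\frac5{60}+\frac{13\cdot55}{60}=12. \]
This contradicts \eqref{eq:A}.

\emph{Case 3: $AB$ is a square.} No point is odd. The two points at infinity of the curve $g=0$ are $k$-rational, and their difference is a non-zero point of $J(k)$. By Shioda's formula \cite{Shioda}, its height is at least $2\chi(\OO_J)=10$ minus a sum of local contributions, each of which is at most $n$. The height is therefore at least $6$, and $\operatorname{rk}J(k)\geq1$.

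By \eqref{eq:ST}, it follows that $\sum n\leq3$. Lemma \ref{lem:congruence} now gives $\sum d\geq57$. Comparing with \eqref{eq:57}, we find that $d=e-n$ at every point, and that $\dim\mathsf{H}=51$. So $h^{3,0}(\mathsf{H})=1$ by \eqref{eq:fit}. But then \eqref{eq:B} and Lemma \ref{lem:localB} give
\[ 2\leq\sum\psi\leq\frac35\sum n\leq\frac95, \]
which is absurd.
\end{proof}

We turn to the arithmetic statements. The stack of smooth quintic surfaces is separated and Deligne--Mumford, with affine coarse space $\mathscr{M}$. After inverting finitely many primes, it has a finite \'etale cover by a smooth affine scheme $M$ \cite{JL2}. Replacing $M$ by a further cover, we may assume that its monodromy on $H^2(X,\ZZ/3\ZZ)$ is trivial. The monodromy group is then torsion-free.

\begin{proposition}\label{prop:W}
Let $W_0\subset M_{\Qbar}$ be an irreducible closed subvariety of positive dimension. Suppose that some point of $W_0(\CC)$ corresponds to a simple quintic. Then, for all $K$ and $S$, the set $W_0\cap M(\OO_{K,S})$ is not dense in $W_0$.
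\end{proposition}

\begin{proof}
Embed $M$ in an affine space. Let $\overline{W}$ be a resolution of the projective closure of $W_0$ on which the preimage of the hyperplane at infinity has simple normal crossings. Write the pull-back of this hyperplane as $L=\sum a_EE$ with $a_E>0$, and let $W$ be its complement. Then $L$ is big and globally generated.

The morphism $W\to W_0$ is proper and birational. So, after enlarging $K$ and $S$, the integral points of $W_0$ outside a proper closed subset lift to integral points $P$ of a model of $W$. They satisfy
\[ h_L(P)=\sum a_E\,m_S(E,P)+O(1). \]
If every $E$ splits, Proposition \ref{prop:approx} bounds $h_L(P)$ outside a proper closed subset, and we conclude by Northcott's theorem.

Suppose, then, that some $E$ does not split. Let $\Gamma_E\subset\Gamma$ be the images of $\Pi_E$ and $\pi_1(W(\CC))$ in the orthogonal group of $\Hpr$. The $\ell$-adic closure of $\Gamma_E$ has finite index in that of $\Gamma$. So their Zariski closures have the same identity component $G$, which is semisimple \cite[4.2.9]{Del1}.

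The local monodromy around $E$ is quasi-unipotent and central in $\Gamma_E$. Some power of it is thus a central unipotent element of $G$, and hence trivial. As $\Gamma$ is torsion-free, the local monodromy itself is trivial. The variation of Hodge structure $\Hpr$ therefore extends to $W\cup E^\circ$ \cite[4.11]{Schmid}, and its monodromy group on $E^\circ$ is $\Gamma_E$.

We claim that its fibre at a very general point $y\in E^\circ(\CC)$ is simple. If not, let $p$ be the orthogonal projector onto a proper non-zero Hodge substructure. Since $y$ is very general, $p$ remains a Hodge class along every path in $E^\circ$. There are only finitely many Hodge classes of given norm and denominator, so $p$ has finite orbit under $\Gamma_E$. It is thus fixed by $G$, and hence by a subgroup of finite index in $\Gamma$.

By the theorem of the fixed part \cite[7.22]{Schmid}, $p$ is then a Hodge class at every point of a finite \'etale cover of $W\cup E^\circ$. So no point of $W_0(\CC)$ corresponds to a simple quintic, contrary to our assumption. This proves the claim.

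Choose a curve $T\subset\overline{W}_\CC$ that meets $E$ transversally at $y$. The limit Hodge structure of the induced family of quintics at $y$ is simple. By Theorem \ref{thm:criterion}, the map $T\setminus\{y\}\to\mathscr{M}$ extends over $y$. As $M$ is finite over $\mathscr{M}$, so does the map to $M$. But $y$ lies over the hyperplane at infinity, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Hermite's theorem, there are a number field $K'$ and a finite set of places $S'$ such that every smooth quintic over $\OO_{K,S}$ lifts to a point of $M(\OO_{K',S'})$. Let $Z$ be the image in $\mathscr{M}_{\Qbar}$ of the union of the positive-dimensional components of the Zariski closure of $M(\OO_{K',S'})$.

Proposition \ref{prop:W} shows that $Z$ satisfies (1). The monodromy group of the universal family is Zariski-dense in the orthogonal group \cite{Beauville}, so a very general quintic is simple. Hence $Z$ is a proper subvariety.

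By construction, the smooth quintics over $\OO_{K,S}$ with moduli point outside $Z$ fall into finitely many $\Qbar$-isomorphism classes. Each such class contains only finitely many $\OO_{K,S}$-isomorphism classes, by the finiteness of twists with good reduction \cite[\S4]{JL1}. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
By Theorem \ref{thm:main}, the set $\mathrm{Hilb}_{5,2}(\OO_{K,S})$ is not dense, for all $K$ and $S$. Javanpeykar--Litt \cite[Main Result V]{JLitt} prove that this implies the non-density of $\mathrm{Hilb}_{5,2}(R)$ for every regular $\ZZ$-finitely generated integral domain $R$ of characteristic zero. A general $R$ becomes regular after inverting one non-zero element.
\end{proof}

\begin{remark}
The subvariety $Z$ constructed above also contains no quintic over a number field whose Galois representation on $\Hpr(X_{\Qbar},\QQ_\ell)$ has open image in the orthogonal group. Such quintics exist over $\QQ$ by Hilbert irreducibility. To see the claim, suppose that one lies on a positive-dimensional component $W_0$ of the closure of the integral points. The connected monodromy group of $W_0$ is non-trivial by infinitesimal Torelli, and it is normalized by an open subgroup of the Galois image. It is therefore $\mathrm{SO}_{52}$. So a very general point of $W_0$ is simple, contradicting Proposition \ref{prop:W}.
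\end{remark}

\end{document}
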